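# Characterizing slopes and the Seifert genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sorya proved that for every knot $K$, all slopes $p/q$ with $q$ sufficiently large are characterizing. The known thresholds depend on the hyperbolic geometry of the knot exterior. We show that $q\ge 40\,g(K)$ suffices whenever $|p|\ne1$. We also show that distinct knots with the same $r$-surgery satisfy $|r|<80\max\{g(K),g(K')\}$. It follows that every slope with $q\ge3$ and $|p/q|\ge164\,g(K)$ is characterizing. These bounds are optimal up to the constants. For $|p|=1$, where no genus bound can exist, we bound the number of exceptions.

## 1. Introduction

Slopes are written $p/q$ in lowest terms with $q\ge1$, and $\cong$ denotes orientation-preserving homeomorphism. A slope is *characterizing* for a knot $K\subset S^3$ if $S^3_K(p/q)\cong S^3_{K'}(p/q)$ implies $K=K'$. Every slope is characterizing for the unknot [KMOS], so we consider only nontrivial knots. We write $E(K)$ for the exterior of $K$ and $g(K)$ for its Seifert genus.

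### Previous results

* Sorya [So] proved that every knot $K$ has a threshold $Q(K)$ such that all slopes with $q\ge Q(K)$ are characterizing. This extended work of Lackenby on hyperbolic knots [L2] and of McCoy on torus knots [M1]. She also proved that all non-integral slopes are characterizing for composite knots.
* Wakelin [W] and Sorya–Wakelin [SW] made $Q(K)$ explicit. Their thresholds involve the systoles and cusp geometry of the hyperbolic JSJ pieces of $E(K)$. They are unbounded among knots of a fixed genus, already for twist knots.
* McCoy [M2] proved that each knot has only finitely many non-characterizing slopes with $q\ge3$. His geometric input is a bound $|r|\le M(K)$ for any slope $r$ shared by distinct prime knots $K,K'$ with $g(K')\le g(K)$. The constant $M(K)$ again depends on the geometry of $E(K)$.

Bounds in terms of the genus alone were known for special families, such as torus knots [M1].

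### New results

**Theorem 1.** *Let $K$ be a knot of genus $g\ge1$. Every slope $p/q$ with $q\ge40g$ and $|p|\neq1$ is characterizing for $K$.*

**Theorem 2.** *If $K\ne K'$ and $S^3_K(r)\cong S^3_{K'}(r)$ for some $r\in\mathbb Q$, then $|r|<80\max\{g(K),g(K')\}$.*

Theorem 2 includes integral slopes and composite knots. Together with McCoy's Floer-theoretic genus bounds, these theorems give the following.

**Corollary 3.** *Let $K$ be a knot of genus $g\ge1$. A slope with $|p/q|\ge164g$ is characterizing for $K$ in each of the following cases:*

1. *$q\ge3$;*
2. *$q=2$, $p>0$, and $K$ has Property SpliFF of [M2] (for example, $K$ is alternating);*
3. *$p>0$ and $K$ has a positive L-space surgery.*

Thus, for every knot of genus $g$, the non-characterizing slopes with $q\ge3$ and $|p|\neq1$ lie in the same finite set
$$q<40g,\qquad |p/q|<164g .$$
Section 7 shows that $40$ cannot be replaced by $1/15$, and that $80$ and $164$ cannot be replaced by $2$.

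The hypothesis $|p|\ne1$ is necessary. For every $q$, Wakelin [W], following Brakes [Br], constructed distinct genus one knots with the same $1/q$-surgery. We can nevertheless count such exceptions. Let $n_{\rm geo}(K)$ be the number of primitive closed geodesics of length less than $0.05$ in the hyperbolic JSJ pieces of $E(K)$. Let $n_{\rm tor}(K)$ be the number of JSJ pieces that are torus knot exteriors.

**Theorem 4.** *There are at most $98\,n_{\rm geo}(K)+2\,n_{\rm tor}(K)$ integers $q\ge80\,g(K)$ for which $1/q$ or $-1/q$ is non-characterizing for $K$.*

**Corollary 5.** *There is a universal constant $C$ such that a knot with crossing number $c$ has at most $Cc^3$ non-characterizing slopes with $q\ge3$.*

These results contain the finiteness theorems of Sorya and McCoy for general knots. For an individual knot, the threshold of [SW] may still be smaller than $40g$. We do not settle McCoy's conjecture [M2] that every knot has only finitely many non-characterizing half-integral slopes.

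### Method

Two surgery descriptions of a manifold give two core curves $z$ and $z'$. The arguments of [L2, W, SW] make $z'$ shorter than every geodesic of $E(K)$, which forces $z=z'$. This is why the systole appears.

We allow $z\ne z'$ and study their linking number. If $q\ge40g$, then $z'$ misses a Seifert surface for $K$. Since $z'$ generates first homology, this forces $|p|=1$. If $|p/q|$ is large, we instead contradict the triangle inequality for the Thurston norm of the exterior of $z\cup z'$.

The JSJ framework is Sorya's. Lemma 2.1 and Case 1 of Section 4 follow [So]. So do the use of fibre slopes and of the cyclic surgery theorem in Case 3, where the new point is to bound everything by the genus.

## 2. Background

### 2.1 Knot exteriors

Let $\mu_J,\lambda_J$ be the meridian and longitude of a knot $J$, and let $\Delta$ denote the distance between slopes. By Gordon–Luecke [GL], an orientation-preserving homeomorphism $E(J)\to E(J')$ forces $J=J'$ and preserves every slope. In particular, two surgery descriptions with isotopic cores have the same knot and the same slope.

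Every JSJ torus of $E(K)$ bounds the exterior $E(J)\subset E(K)$ of a nontrivial knot $J$, called a *companion*. The map $H_1(E(J))\to H_1(E(K))$ is multiplication by the *winding number* $w\ge0$, and $g(K)\ge w\,g(J)$ [Sch].

The JSJ piece containing the boundary of a knot exterior is called *outermost*. Each piece of $E(K)$ is outermost in $E(J)$, where $J$ is $K$ or a companion. There are four types [Bu].

* **Hyperbolic.** Filling along $\mu_J$ gives $S^3$ or an unlink exterior, which is not hyperbolic.
* **Torus knot exterior.** Here $J=T_{r,s}$ with $|r|,s\ge2$. The exceptional fibres have orders $|r|$ and $s$, and the regular fibre is $rs\mu_J+\lambda_J$.
* **Cable space.** Here $J=C_{r,s}(J_0)$ with $J_0$ nontrivial and $s\ge2$. There is one exceptional fibre, of order $s$. The regular fibre is $rs\mu_J+\lambda_J$ on one boundary torus and $r\mu_{J_0}+s\lambda_{J_0}$ on the other.
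* **Composing space.** Here $J$ is composite. The piece is the product of $S^1$ with a planar surface having at least three boundary components. The fibre is the meridian on every boundary torus, and the components of its complement in $E(J)$ are the exteriors of the prime summands.

We reserve the word *cable* for the third type. We have $g(T_{r,s})=\frac12(|r|-1)(s-1)$ and $g(C_{r,s}(J_0))=s\,g(J_0)+\frac12(|r|-1)(s-1)$. In both cases it follows that
$$|r|,\,s\le 2g(J)+1,\qquad |rs|\le4g(J)+2. \tag{1}$$

An orientable Seifert manifold with nonempty incompressible boundary has a unique fibration up to isotopy, unless it is an $I$-bundle over the torus or Klein bottle [J, VI.18]. In particular, the Seifert pieces above have unique fibrations.

For a surgery $Y=S^3_J(p/q)$, we write $M$ for the outermost piece of $E(J)$, $X=M(p/q)$ for its filling, and $z\subset X$ for the core. Primes denote the same objects for a second description $Y=S^3_{J'}(p/q')$. Each core generates $H_1(Y)=\mathbb Z/p$. Hence
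$$\text{if $z'\subset E(J)$ is null-homologous in $E(J)$, then $|p|=1$.} \tag{2}$$
This applies if $z'$ misses a Seifert surface for $J$. It also applies if $z'$ lies in the exterior of a companion with winding number zero.

If $M$ is Seifert fibred with fibre slope $f\neq p/q$, then the fibration extends over $X$, with $z$ a fibre of order $\Delta(f,p/q)$. If $J=C_{r,s}(J_0)$, then
$$p\mu_{J_0}+qs^2\lambda_{J_0}\ \text{ is null-homologous in }X. \tag{3}$$
If moreover $|p-qrs|=1$, then $Y\cong S^3_{J_0}(p/(qs^2))$. See [Go, Lemma 3.3 and Corollary 7.3].

**Lemma 2.1.** *Let $J=C_{r,s}(J_0)$ and $J'=C_{r',s'}(J_0')$. Suppose $p\ne0$, $|p-qrs|\ge2$ and $|p-q'r's'|\ge2$. If an orientation-preserving homeomorphism $S^3_J(p/q)\to S^3_{J'}(p/q')$ takes $X$ to $X'$, then $J=J'$ and $q=q'$.*

*Proof.* The homeomorphism takes $E(J_0)$ to $E(J_0')$, so $J_0=J_0'$ and slopes on this torus are preserved. The manifold $X$ fibres over a disc with two cone points, so its regular fibre generates the centre of $\pi_1X$. The same holds for $X'$, and hence $r/s=r'/s'$. Now (3) gives $qs^2=q's^2$. ∎

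### 2.2 Hyperbolic geometry

All hyperbolic manifolds are orientable and of finite volume. Their hyperbolic structures are unique up to isotopy, by Mostow–Prasad rigidity together with Waldhausen's theorem and [GMT].

For a slope $\sigma$ on a cusp, let $\ell(\sigma)$ be its length on the maximal horocusp at that one cusp. Let $A$ be the area of the boundary of this horocusp. The *normalized length* is $L(\sigma)=\ell(\sigma)/\sqrt A$. Slopes $\sigma_i$ on distinct cusps have *total normalized length* $L$, where $L^{-2}=\sum L(\sigma_i)^{-2}$. Note that $L\le L(\sigma_i)$.

We use the following results.

* **(G1)** $A\ge2\sqrt3$ [GHMTY, Theorem 1.2], and $\ell(\sigma)\ell(\sigma')\ge A\,\Delta(\sigma,\sigma')$.
* **(G2)** If $\ell(\sigma)>6$, then filling along $\sigma$ gives a hyperbolic manifold ([A], [L1], and geometrization).
* **(G3)** The boundary curves of an essential surface $F$ on a given cusp have total length at most $6|\chi(F)|$ [A, Theorem 5.1].
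* **(G4)** A filling with total normalized length $L\ge7.823$ is hyperbolic. Its cores form a geodesic link of total length less than $2\pi/(L^2-28.78)$ ([HK], [FPS, Corollary 6.13]).
* **(G5)** Suppose a geodesic link has components of length at most $0.0996$ and total length $\Lambda\le0.1396$. Then its complement is hyperbolic, and its meridians have total normalized length $L$ with $L^2>2\pi/\Lambda-16.17$ [FPS, Corollary 6.13].
* **(G6)** $0.104$ is a Margulis number [Me]. In particular, distinct primitive closed geodesics shorter than $0.104$ are simple and disjoint.

## 3. Seifert surfaces and the second core

**Lemma 3.1.** *A knot $J$ of genus $g$ has a genus $g$ Seifert surface $S$ with the following properties.*

*(a) For each hyperbolic piece $P$ of $E(J)$, every component of $S\cap P$ is essential and has nonempty boundary and negative Euler characteristic. Moreover $|\chi(S\cap P)|\le2g-1$.*

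*(b) If a companion $J_0$ has nonzero winding number, then $S\cap\partial E(J_0)$ consists of at least one and at most $3(2g-1)$ longitudes of $J_0$.*

*Consequently $\lambda_J$, and each $\lambda_{J_0}$ as in (b), has length at most $6(2g-1)$ in any adjacent hyperbolic piece.*

*Proof.* Isotope a minimal genus Seifert surface to meet the JSJ tori minimally. The intersection curves are then essential in $S$ and in the tori, and they cut off no annulus parallel into a JSJ torus. Every subsurface cut out by these curves has $|\chi|\le2g-1$. An orientable incompressible surface in an irreducible manifold with toral boundary is boundary-incompressible unless it is a boundary-parallel annulus. Hyperbolic pieces contain no essential annuli, so (a) follows.

In (b), the intersection represents a nonzero multiple of $\lambda_{J_0}$, so it is a nonempty union of longitudes. An essential annulus in $E(J_0)$ has a fibre slope, which is never $\lambda_{J_0}$. Thus each component of $S\cap E(J_0)$ has $\chi<0$, and so has at most $3|\chi|$ boundary curves.

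The last assertion follows from (G3). ∎

For real $\kappa\ge1$, call a slope $p/q$ *$\kappa$-long for $J$* if
$$\max\Big\{q,\ \frac{|p|}{2g(J)-1}\Big\}\ge40\kappa .$$

**Lemma 3.2.** *Suppose $M$ is hyperbolic and $p/q$ is $\kappa$-long for $J$. Then $L(p/q)^2>153.9\,\kappa^2$, the manifold $X$ is hyperbolic, and $z$ is isotopic to a geodesic of length less than $2\pi/(125\kappa^2)<0.051$.*

*Proof.* We have $\ell(\mu_J)\le6$ by (G2) and $\ell(\lambda_J)\le6(2g(J)-1)$ by Lemma 3.1. So (G1) gives $\ell(p/q)\ge40\kappa A/6$, and
$$L(p/q)^2\ge\frac{1600\,\kappa^2\cdot2\sqrt3}{36}>153.9\,\kappa^2 .$$
Now apply (G4). ∎

**Proposition 3.3.** *Let $Y=S^3_J(p/q)=S^3_{J'}(p/q')$, where both slopes are $\kappa$-long and the cores are not isotopic. Suppose $M'$ is hyperbolic, and that either $X'=X$ or $X'$ is a non-outermost piece of $E(J)$. If $X'=X$, take both cores to be geodesics. Then:*

*(a) $z'$ lies in a hyperbolic piece $P$ of $E(J)$, and $P\setminus z'$ is hyperbolic. In $P\setminus z'$, the meridian of $z'$ has $L^2>46\kappa^2$. If $X'=X$, so does the meridian of $z$.*

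*(b) $J$ has a minimal genus Seifert surface meeting $z'$ transversely in fewer than $(2g(J)-1)/(2\kappa-1)$ points.*

*Proof.* (a) If $X'\ne X$, take $P=X'$. Then $P\setminus z'=M'$, and Lemma 3.2 applies.

If $X'=X$, then $M$ is hyperbolic, since no filling of a Seifert piece is hyperbolic. By Lemma 3.2 and (G6), the cores are disjoint geodesics. Each is shorter than $0.051$, and their total length is less than $2\pi/(62.5\kappa^2)<0.101$. By (G5), $X\setminus(z\cup z')$ is hyperbolic, and both meridians have
$$L^2>62.5\kappa^2-16.17>46\kappa^2 .$$
Take $P=M$, the exterior of $z$ in $X$.

(b) Let $m$ be the meridian of $z'$. By (a) and (G1), $\ell(m)^2>92\sqrt3\,\kappa^2$, so $\ell(m)>12\kappa$.

Take $S$ from Lemma 3.1. Isotope $F=S\cap P$ rel boundary to minimize the number $t$ of its transverse intersections with $z'$. Let $F^\circ$ be the resulting punctured surface.

Suppose $F^\circ$ had a compressing disc $D$ in $P\setminus z'$. As $F$ is incompressible, $\partial D$ bounds a disc in $F$, and that disc must meet $z'$. Since $P$ is irreducible, the two discs cobound a ball. Isotoping $F$ across this ball reduces $t$, a contradiction.

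So $F^\circ$ is incompressible. All its components have negative Euler characteristic, so it is essential. By (G3),
$$t\,\ell(m)\le6\,(2g(J)-1+t).$$
Hence $t\le 6(2g(J)-1)/(\ell(m)-6)<(2g(J)-1)/(2\kappa-1)$. ∎

## 4. Large denominators

Theorem 1 is contained in the following statement.

**Proposition 4.1.** *Suppose $K\neq K'$ and $S^3_K(p/q)\cong S^3_{K'}(p/q)$, where $q\ge40g$ and $g=g(K)$. Then $|p|=1$, and one of the following holds.*

*(i) The outermost piece of $E(K')$ is hyperbolic.*

*(ii) Some piece of $E(K)$ is a torus knot exterior whose exceptional fibres have orders $s$ and $qs\pm1$, for some $s\ge2$.*

*Proof.* Call the surgered manifold $Y$. Note that $p\ne0$, because $q>1$.

**Removing a cable.** If $K=C_{v,u}(J)$ with $|p-quv|=1$, replace $K$ by $J$. Otherwise put $J=K$ and $u=1$. Define $J',u'$ in the same way from $K'$. Then
$$Y=S^3_J\big(p/(qu^2)\big)=S^3_{J'}\big(p/(qu'^2)\big),\qquad g(J)\le g .$$
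Both slopes are $g$-long. From now on $M,X,z$ and $M',X',z'$ refer to these descriptions.

Suppose $u>1$ and $J$ is a cable or torus knot with parameters $(r,s)$. Then $|p-qu^2rs|\ge2$. Indeed, this number is nonzero. If it were $1$, then $q\ge3$ would give $uv=u^2rs$, contradicting $\gcd(u,v)=1$. The same holds for $J'$.

By [So, Proposition 3.6], which applies whenever $q\ge3$, the JSJ pieces of $Y$ are $X$ and the non-outermost pieces of $E(J)$. The same holds for $J'$. We isotope the two decompositions to agree.

If $J=J'$ and $u=u'$, then $K=K'$. This is clear for $u=1$. For $u>1$, the equations $|p-quv|=|p-quv'|=1$ give $v=v'$. Therefore
$$(J,u)\ne(J',u'). \tag{4}$$
In particular, $z$ and $z'$ are not isotopic.

**Case 1: $M$ or $M'$ is a composing space.** This case is symmetric, so suppose $M$ is a composing space. Then $X$ has at least two boundary components, and $z$ is its only exceptional fibre. Every component of $Y\setminus X$ is a nontrivial knot exterior whose meridian is the fibre of $X$.

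If $X\ne X'$, then $X$ is a piece of $E(J')$ with exactly one exceptional fibre, so it is a cable space. Then one component of $Y\setminus X$ is a knot exterior whose meridian is not the fibre. This contradicts [GL].

So $X=X'$, and $M'$ is also a composing space. Both cores are the exceptional fibre of $X$, contradicting (4). From now on, neither $M$ nor $M'$ is a composing space.

**Case 2: $M'$ is hyperbolic.** Apply Proposition 3.3(b) with $\kappa=g$. It gives a Seifert surface for $J$ disjoint from $z'$, so $|p|=1$ by (2). No cable can be removed when $|p|=1$, since $|p-quv|\ge2q-1$ for any cable $C_{v,u}$. Thus $J'=K'$, and (i) holds.

**Case 3: $M'$ is a cable space.** Write $J'=C_{r,s}(J_0')$ and $a=|p-qu'^2rs|\ge2$. Then $X'$ fibres over a disc with cone points of orders $a$ and $s$. If $X=X'$, then $M$ is a cable space, and Lemma 2.1 contradicts (4).

So $X'$ is a non-outermost Seifert piece of $E(J)$ with connected boundary. It is therefore the exterior of a companion $T=T_{\pm a,s}$ of $J$. We have $Y=E(T)\cup E(J_0')$.

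On the common boundary torus, let $f$ be the fibre of $E(T)$ and let $\tau=\mu_{J_0'}$. Since $\gcd(p,s)=\gcd(a,s)=1$, statement (3) shows that $\lambda_T$ has slope $p/(qu'^2s^2)$, in lowest terms, in the coordinates of $J_0'$. Hence
$$\Delta(\tau,\lambda_T)=qu'^2s^2\ge4q,\qquad \Delta(\tau,f)=s,\qquad\Delta(\lambda_T,f)=as. \tag{5}$$

Suppose first that $T$ has winding number zero. Then $|p|=1$ by (2), so $u=u'=1$. Also $\mu_T$ is null-homologous in $E(J)\setminus\operatorname{int}E(T)$, so $\mu_T=\lambda_{J_0'}$. Thus $|r|=\Delta(f,\mu_T)=1$ and $a=qs\pm1$, which is (ii).

Now suppose the winding number is nonzero. Let $P$ be the piece of $E(J)$ adjacent to $E(T)$. The outermost piece of $E(J_0')$ is $P$ if $P\neq M$, and is $X$ if $P=M$. We rule out each type of $P$.

*$P$ is a composing space.* Then $P\neq M$, and its fibre on $\partial E(T)$ is both $\mu_T$ and $\tau$. This gives $\Delta(\tau,\lambda_T)=1$, contradicting (5).

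*$P$ is a cable space.* It is outermost for a knot $C_{r_1,s_1}(T)$, which is either $J$ or a companion of nonzero winding number. Both this knot and $T$ have genus at most $g$. So $|r_1|,a\le2g+1$ by (1).

The fibre $f_1=r_1\mu_T+s_1\lambda_T$ of $P$ differs from $f$. The outermost piece of $E(J_0')$ has fibre $f_1$ and has an exceptional fibre. It is therefore a cable space or a torus knot exterior, and so $\Delta(\tau,f_1)=1$. The Plücker relation for four vectors in $\mathbb Z^2$ gives
$$\Delta(\tau,\lambda_T)\,\Delta(f,f_1)\le\Delta(\tau,f)\,\Delta(\lambda_T,f_1)+\Delta(\tau,f_1)\,\Delta(\lambda_T,f).$$
By (5), $qs^2\le s|r_1|+as$. Hence $q\le2g+1$, a contradiction.

*$P$ is hyperbolic.* Let $W$ be obtained from $E(J)\setminus\operatorname{int}E(T)$ by filling along $\tau$. Then $W(p/(qu^2))=E(J_0')(\tau)=S^3$, so $W$ is irreducible. Also $W(\mu_J)$ is a filling of a solid torus, so it has cyclic fundamental group. These two slopes have distance $qu^2>1$. By the cyclic surgery theorem [CGLS], $W$ is Seifert fibred.

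If $P(\tau)$ were hyperbolic, it would be a JSJ piece of $W$. So it is not hyperbolic, and $\ell(\tau)\le6$ in $P$ by (G2). Lemma 3.1 gives $\ell(\lambda_T)\le6(2g-1)$. By (G1) and (5),
$$8\sqrt3\,q\le36(2g-1),$$
again a contradiction.

**Case 4: $J'$ is a torus knot.** Then $X=Y$ is Seifert fibred, so $J$ is also a torus knot by Lemma 3.2. Write $J=T_{\epsilon a,b}$ and $J'=T_{\epsilon'c,d}$, with $a,b,c,d\ge2$ and $\epsilon,\epsilon'=\pm1$. Put
$$e=p-qu^2\epsilon ab,\qquad e'=p-qu'^2\epsilon'cd .$$
By [Mo], $Y$ is a lens space exactly when $|e|=1$, and otherwise it fibres over $S^2(a,b,|e|)$. The same holds for $J'$. So either $|e|=|e'|=1$, or both exceed $1$ and $\{a,b,|e|\}=\{c,d,|e'|\}$ as multisets.

*Suppose $|e|=|e'|$.* Since $e\equiv e'\equiv p\pmod q$ and $q\nmid2p$, we have $e=e'$. Hence $\epsilon=\epsilon'$ and $u^2ab=u'^2cd$. If $|e|>1$, then $\{a,b\}=\{c,d\}$ and $u=u'$, contradicting (4).

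If $|e|=1$, then $u=u'=1$ by the remark on removing cables. So $ab=cd$. By [Mo], the lens spaces $L(|p|,qb^2)$ and $L(|p|,qd^2)$ are homeomorphic. Since $(qc^2)(qd^2)\equiv1\pmod p$, their classification gives $b^2\equiv\pm c^2$ or $\pm d^2\pmod p$.

By (1), each of $b,c,d$ is at most $ab/2\le3g$. So the sum of any two of their squares is at most $3g\,ab<qab-1\le|p|$. Thus $b\in\{c,d\}$, and $J=J'$. This contradicts (4).

*Suppose $|e|\ne|e'|$.* After relabelling, $|e|=c$, $|e'|=a$ and $b=d$. Put $k=|u'^2\epsilon'c-u^2\epsilon a|$. Then
$$0<qbk=|e-e'|\le a+c,\qquad c\le u^2a+k .$$
Hence $(2q-1)k\le2u^2a$. It follows that $q\le u^2a$ and $c\le2u^2a$.

If $u=1$, then $q\le a\le2g+1$, a contradiction. If $u>1$, then $K=C_{v,u}(J)$ with $|p-quv|=1$, and
$$q\,|uv-\epsilon u^2ab|\le|e|+1=c+1\le3u^2a .$$
Therefore $|uv|\ge u^2ab-u^2a\ge u^2a\ge q$. But $|uv|\le4g+2$ by (1), a contradiction. ∎

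## 5. Numerator $\pm1$

*Proof of Theorem 4.* Let $q\ge80g(K)$, and suppose $K'\ne K$ shares a $\pm1/q$-surgery with $K$. Apply Proposition 4.1. Each torus knot piece accounts for at most two values of $q$ in alternative (ii).

In alternative (i), apply Proposition 3.3(a) with $\kappa=2$. The core $z'$ lies in a hyperbolic piece $P$ of $E(K)$, and its meridian $m$ has $L(m)^2>184$ in $P\setminus z'$. By (G4), $z'$ is isotopic in $P$ to a geodesic of length less than $2\pi/(184-28.78)<0.05$. It remains to show that each such geodesic accounts for at most $98$ values of $q$.

The geodesic determines $P\setminus z'$ and $m$. The meridian $\mu_{K'}$ is a slope on the same cusp as $m$, and $q=\Delta(m,\mu_{K'})$. We claim that $L(\mu_{K'})^2<92$.

Recall that $M'(\mu_{K'})$ is not hyperbolic. If $X\ne X'$, then $P\setminus z'=M'$, and the claim follows from (G4). If $X=X'$, then $M'(\mu_{K'})$ is obtained from $P\setminus z'$ by filling along $\mu_{K'}$ and the meridian of $z$. The latter slope has $L^2>184$, so (G4) gives
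$$L(\mu_{K'})^{-2}>7.823^{-2}-184^{-1}>92^{-1}.$$
This proves the claim.

By (G1), any two slopes with $L^2<92$ have distance less than $97$. As in [A], such slopes inject into the projective line over $\mathbb F_{97}$. So there are at most $98$ of them. ∎

## 6. Slopes of large absolute value

*Proof of Theorem 2.* Let $G=\max\{g(K),g(K')\}$. Suppose $Y=S^3_K(p/q)=S^3_{K'}(p/q)$ with $K\ne K'$ and $|p/q|\ge80G$. Then the slope is $1$-long for both knots, $|p|>1$, and the cores $z,z'$ are not isotopic. By [So, Theorem 2], $q=1$ if either knot is composite.

**Step 1: the JSJ decomposition.** There are three possibilities for $X$.

* If $M$ is hyperbolic, then so is $X$, by Lemma 3.2.
* If $K$ is a cable or torus knot with parameters $(r,s)$, put $e=p-qrs$. By (1), $e$ has the sign of $p$, and $|e|\ge76G-2>2G+1$. The core $z$ is an exceptional fibre of order $|e|$.
* If $K$ is composite, then $X$ is the product of $S^1$ with a planar surface. The core is a fibre, so it is isotopic within $X$ to the meridian of each prime summand.

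Unless $K$ has exactly two prime summands, $X$ is closed, or is hyperbolic, or has incompressible boundary and a unique fibration, which extends that of $M$. In these cases the JSJ pieces of $Y$ are $X$ and the non-outermost pieces of $E(K)$.

Suppose $K=K_1\#K_2$ with both summands prime. Then $X=T^2\times I$, and $p\mu_K+\lambda_{K_1}+\lambda_{K_2}=0$ in $H_1(X)$. Fibrations on the two sides can match only if each $K_i$ is a cable or torus knot, with parameters $(r_i,s_i)$, and $p=r_1s_1+r_2s_2$. By (1) this would give $|p|\le4G+4$. So $X$ is a collar of a JSJ torus of $Y$, and the pieces of $Y$ are the non-outermost pieces of $E(K)$.

The same analysis applies to $K'$. We may therefore assume that $X$ and $X'$ are equal or have disjoint interiors.

**Step 2: neither knot is a cable or torus knot.** By symmetry, suppose $K'$ is one. If $X'\ne X$, then $X'$ is outermost for a companion of $K$. This companion has nonzero winding number by (2), so it has genus at most $G$. But $X'$ has an exceptional fibre of order greater than $2G+1$, contradicting (1).

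So $X=X'$, and the knots are both cables or both torus knots. For cables, Lemma 2.1 gives $K=K'$. For torus knots, $\{|r|,s,|e|\}=\{|r'|,s',|e'|\}$ as multisets. The largest entries are $|e|$ and $|e'|$, and $e,e'$ have the same sign. Thus $rs=r's'$ and $\{|r|,s\}=\{|r'|,s'\}$, so again $K=K'$.

**Step 3: small Seifert surfaces.** If $X=X'$ and the knots are composite, then both cores are isotopic to the meridian of a component of $Y\setminus X$. This is impossible. If $X=X'$ is hyperbolic, take the cores to be geodesics. In every remaining case the cores are now disjoint. Let $N$ be the exterior of $z\cup z'$ in $Y$.

We claim that $K$ has a minimal genus Seifert surface meeting $z'$ in at most $3(2G-1)$ points. If $M'$ is hyperbolic, this follows from Proposition 3.3(b) with $\kappa=1$.

Otherwise $K'$ is composite and $X\neq X'$. Some component of $Y\setminus X'$ does not contain $X$, so it is the exterior of a companion $J_0$ of $K$. Isotope $z'$ within $X'$ to $\mu_{J_0}$; this does not change $N$. The winding number of $J_0$ is nonzero by (2), so Lemma 3.1(b) proves the claim.

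The claim also holds with the knots interchanged. Let $\alpha,\alpha'\in H^1(N;\mathbb Z)$ be the restrictions of generators of $H^1(E(K))$ and $H^1(E(K'))$. They are dual to the punctured Seifert surfaces. The Thurston seminorm $x$ of $N$ [T] therefore satisfies
$$x(\alpha),\ x(\alpha')\le4(2G-1)<8G. \tag{6}$$

**Step 4: the triangle inequality.** Regard $N$ as the exterior of the link $K\cup z'$ in $S^3$. Its linking number $k$ is nonzero by (2). The meridian $\mu$ of $K$ and the meridian $m$ of $z'$ form a basis of $H_1(N)$. Choose signs so that the dual basis is $\alpha,\beta$.

In $E(K')$ the curve $m$ has slope $p/q$, so we may assume $\alpha'(m)=p$. The meridian of $z$ bounds a disc in $E(K')$, and its class in $H_1(N)$ is $p\mu+q\lambda_K=p\mu+qk\,m$. Hence $\alpha'(\mu)=-qk$. Thus
$$p\beta=\alpha'+qk\,\alpha .$$
By (6),
$$|p|\,x(\beta)\le8Gq\,(1+|k|). \tag{7}$$

Choose a norm-minimizing surface dual to $\beta$ whose boundary curves are essential and coherently oriented on each torus. Its boundary consists of one longitude of $z'$ and $|k|$ copies of $\mu$. Since $\mu$ has infinite order in $H_1(N)$, all these curves lie on a single component $F$. So $-\chi(F)\ge|k|-1$.

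The surface $F$ is not an annulus. If $q=1$, then $\mu$ is a longitude of $z$, and an annulus would make $z$ and $z'$ isotopic. If $q\ge2$, then $M'$ is hyperbolic. By Proposition 3.3(a), the JSJ piece of $N$ adjacent to $z'$ is then hyperbolic, so no essential annulus ends on that boundary torus.

Therefore
$$x(\beta)\ge\max\{1,|k|-1\}\ge\tfrac13(1+|k|).$$
Now (7) gives $|p/q|\le24G$, a contradiction. ∎

*Proof of Corollary 3.* Suppose $K'\neq K$ shares the $p/q$-surgery with $K$. By Theorem 1, $q\le40g-1$. It follows that
$$12+4q^2-2q+4qg\le164\,gq\le|p| .$$
McCoy proved that this lower bound on $|p|$ forces $g(K')=g$ in each of the three cases. See [M1, Theorem 1.7] for the first, [M2, §1.3] for the second, and [M1, Theorem 1.8] for the third. Theorem 2 then gives $|p/q|<80g$, a contradiction. ∎

*Proof of Corollary 5.* Let $g$ be the genus, so $g\le c/2$. By Corollary 3, there are $O(g^3)$ non-characterizing slopes with $3\le q<80g$. By Theorems 1 and 4, there are $O(n_{\rm geo}+n_{\rm tor})$ with $q\ge80g$.

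The exterior has a triangulation with $O(c)$ tetrahedra, so $n_{\rm tor}=O(c)$ by Kneser–Haken finiteness. Its simplicial volume is also $O(c)$, and hence so is the total volume of its hyperbolic pieces. By (G6), the geodesics shorter than $0.05$ have disjoint Margulis tubes, whose volumes are bounded below by a universal positive constant. Hence $n_{\rm geo}=O(c)$. ∎

## 7. The linear bounds are optimal

We use the classical device of surgery on a link with two unknotted components; compare [Br, W].

**Proposition 7.1.** *Let $q\ge1$, and let $a,b\ge2$ be distinct integers. The knots*
$$K=C_{qab^2+1,\,a}(T_{qb+1,\,b}),\qquad K'=C_{qa^2b+1,\,b}(T_{qa+1,\,a})$$
*are distinct and have genus $g=\frac12\,q\,ab(ab-1)$. They share the surgery of slope $r=(q^2a^2b^2-1)/q$, and $r>2g$.*

*Proof.* Let $O_1\cup O_2$ be a Hopf link. In disjoint tubular neighbourhoods of $O_1$ and $O_2$, take the curves $A=\mu_{O_1}+a\lambda_{O_1}$ and $B=\mu_{O_2}+b\lambda_{O_2}$. Both are unknotted, and their linking number is $\pm ab$. Perform $-1/q$-surgery on both.

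Surgery on $B$ alone gives $S^3$, by $q$ full twists along a disc bounded by $B$. The curves $O_1$ and $B$ are regular fibres of a Seifert fibration of $S^3$ whose only exceptional fibre is $O_2$, of order $b$. So $O_1$ is the closed $b$-braid $\sigma_1\cdots\sigma_{b-1}$ with axis $B$.

The twisting turns $O_1$ into $T_{qb+1,b}$ and increases its framing by $qb^2$. Hence it turns $A$ into $K$, and it changes the surgery coefficient of $A$ to $-1/q+qa^2b^2=r$. Interchanging $A$ and $B$ presents the same oriented manifold as $S^3_{K'}(r)$.

The outermost pieces of the two knot exteriors have exceptional fibres of different orders $a$ and $b$, so $K\ne K'$. The genus formula for cables gives the stated value of $g$. Finally, $r-2g=qab-1/q>0$. ∎

Taking $(a,b)=(2,3)$ gives, for every $q$, a non-characterizing slope with $|p|\ne1$ and $q=g/15$. Fixing any $q$ and letting $ab$ grow gives non-characterizing slopes greater than $2g$, with $g$ arbitrarily large. So none of the bounds in Theorem 1, Theorem 2 and Corollary 3(1) can be made sublinear in the genus.
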